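\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title{Complete manifolds with pinched isotropic curvature\\ of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brendle, Chen, Cho and Brendle--Tsiamis classified the compact manifolds of dimension $n\ge5$ that have positive isotropic curvature and no incompressible space forms. We prove a local and quantitative decomposition theorem which needs no topological hypothesis, no upper curvature bound and no noncollapsing. As a consequence, a complete manifold of dimension $n\geq5$ whose isotropic curvature is at least $\theta\,\scal>0$, and whose scalar curvature decays no faster than $\Lambda(n,\theta)/d^2$, is a connected sum of quotients of $S^n$ and $S^{n-1}\times\R$. The quadratic rate is optimal. We also prove Gromov's width bound with a constant depending on $\theta$.
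\end{abstract}

\section{Introduction}

\subsection{Pinched isotropic curvature}

Let $R$ be an algebraic curvature tensor on $\R^n$, $n\ge4$. For a complex two-form $\varphi$ we write $R(\varphi)=R(\varphi,\bar\varphi)$. The curvature tensor $I=\frac12\id\wedge\id$ of the unit sphere is normalized by $I(\varphi)=|\varphi|^2$. Every decomposable complex two-form is a multiple of
\begin{equation}\label{phi}
\varphi=(e_1+i\mu e_2)\wedge(e_3+i\lambda e_4),\qquad \lambda,\mu\in[0,1],
\end{equation}
for some orthonormal four-frame. The cone $C_{PIC2}$ is defined by $R(\varphi)\ge0$ for all these forms, and $C_{PIC1}$ by the forms with $\mu=1$. The cone $C_{PIC}$ is defined by the forms with $\lambda=\mu=1$, whose multiples are called \emph{isotropic}. Put
\[
\iso(R)=\min\,(R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}),
\]
the minimum being over orthonormal four-frames. The PIC condition of Micallef and Moore \cite{MM} is $\iso>0$.

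We call $R$ \emph{$\theta$-pinched} if $\iso(R)\ge\theta\,\scal(R)>0$. A metric that is $\theta$-pinched for a constant $\theta>0$ is uniformly PIC in the sense of \cite{Br19}. This condition is scale invariant and holds on every compact PIC manifold. It places no upper bound on the curvature.

\subsection{The Ricci flow and pinching cones}

In a suitable moving frame, the curvature of a Ricci flow satisfies $\partial_tR=\Delta R+Q(R)$, where $Q(R)=R^2+R^{\#}$. By a \emph{cone} we mean a closed, convex, $O(n)$-invariant cone of algebraic curvature tensors whose nonzero elements have positive scalar curvature. A cone $C$ with nonempty interior is \emph{transversal} if $\xi(Q(R))>0$ whenever $R\in C\setminus\{0\}$ and $\xi\ne0$ is a linear functional with $\xi\geq0$ on $C$ and $\xi(R)=0$. Following B\"ohm and Wilking \cite{BW}, one proves pinching estimates by constructing continuous families of transversal cones.

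\subsection{Some related results}

Suppose that $M^n$ is compact and PIC, and contains no nontrivial incompressible $(n-1)$-dimensional space form. Then $M$ is a finite connected sum of quotients of $S^n$ and $S^{n-1}\times\R$. This was proved by Brendle \cite{Br19} for $n\ge12$, by Chen \cite{Chen} for $n\ge9$, by Cho \cite{Cho} for $n=8$, and by Brendle and Tsiamis \cite{BT} for all $n\ge5$. For $n=4$ see \cite{Ha97,CTZ}.

In the preprint \cite{Hu1}, Huang removes the topological hypothesis for $n\geq 8$, and observes that only the pinching estimate is missing in lower dimensions. In \cite{Hu2} he treats open manifolds of dimension $n\ge12$ with $\iso\ge\sigma>0$, bounded curvature and positive injectivity radius.

Gromov \cite{Gro} conjectured that $\iso\ge\sigma>0$ bounds the Urysohn $1$-width by $C(n)\sigma^{-1/2}$. Chow and Wang \cite{CW} disproved this.

\subsection{Main results}

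A \emph{locally finite connected sum} is formed from countably many manifolds by removing a locally finite family of balls and gluing the boundary spheres in pairs in the standard way.

\begin{theorem}\label{main}
Let $n\ge5$. There are constants $\Lambda(n,\theta)$ such that the following are equivalent for a connected $n$-manifold $M$ with a base point $o$.
\begin{enumerate}
\item $M$ has a complete metric with $\scal\ge1$ which is $\theta$-pinched for some $\theta>0$.
\item For some $\theta>0$, $M$ has a complete $\theta$-pinched metric with $d(o,\cdot)^2\,\scal\ge\Lambda(n,\theta)$ outside a compact set.
\item $M$ is diffeomorphic to a locally finite connected sum of quotients of $S^n$ and $S^{n-1}\times\R$ by standard isometries.
\end{enumerate}
\end{theorem}

For compact $M$, condition 2 says only that $M$ has a PIC metric. So Theorem \ref{main} contains the connected sum decompositions above for $n\geq5$, with no hypothesis on incompressible space forms. Section \ref{examples} shows that the quadratic rate is optimal, that $\Lambda$ must depend on $\theta$, and that pinching cannot be replaced by $\iso\geq1$. For positive scalar curvature in dimension three, compare \cite{BGS}.

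The theorem comes from a local statement. A \emph{cut} in $M$ is an embedded space form $S^{n-1}/\Gamma\times\{0\}$ together with a collar $S^{n-1}/\Gamma\times(-\eps,\eps)$. A locally finite family of disjoint cuts splits $M$ into \emph{pieces}. We \emph{cone off} a piece by collapsing each boundary component to a point, with the orbifold chart $(w,z)\mapsto|z|w$. A piece is \emph{spherical} if the result is diffeomorphic to $S^n/G$ for a finite group $G\subset O(n+1)$.

\begin{theorem}\label{local}
Let $n\ge5$ and $\theta>0$. There is $L=L(n,\theta)$ with the following property. Let $\Omega$ be a bounded open subset of a complete manifold $(M^n,g)$, and suppose that $g$ is $\theta$-pinched with $\scal\ge\sigma>0$ on $\Omega$. Then there are finitely many disjoint cuts in $\Omega$ such that every point at distance greater than $L\sigma^{-1/2}$ from $M\setminus\Omega$ lies in a spherical piece of $g$-diameter at most $L\sigma^{-1/2}$.
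\end{theorem}

\begin{corollary}\label{width}
Let $(M^n,g)$, $n\ge5$, be complete and $\theta$-pinched with $\scal\ge\sigma>0$. Then $M$ splits into spherical pieces of diameter at most $2L\sigma^{-1/2}$. In particular, there is a continuous map from $M$ to a graph whose fibers have diameter at most $2L\sigma^{-1/2}$.
\end{corollary}

Thus Gromov's bound holds once the constant is allowed to depend on $\theta$. Our constants are not explicit, and we do not treat $n=4$.

The proof has three parts.
\begin{enumerate}
\item The cones of \cite{Br19,Chen,BT} require an almost two-nonnegative Ricci tensor, and the preliminary estimate leading to them depends on an upper bound for the initial curvature. In Section 3 we modify Brendle's first family so that it exhausts the interior of $C_{PIC}$. This gives pinching estimates that depend only on $n$ and $\theta$.
\item In Section 4 we find necks without any noncollapsing. Surgery is done at discrete times, at a fixed multiple of the smallest curvature scale. As in \cite{HK}, the necks are found along geodesics that leave the region of high curvature.
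\item In Section 5 we alternate flow and surgery on shrinking domains, keeping $|\Rm|\le A/t$. Without surgery, this iteration is due to Hochard \cite{Ho} and Simon--Topping \cite{ST}. Lee and Topping \cite{LT} combined it with pinching cones and local covers.
\end{enumerate}
Section 2 collects formulas and quoted results, and Section 6 proves Theorem \ref{main}. We use the cones of \cite{BT}, but not the classification theorems for manifolds listed above.

\section{Some formulas and quoted results}

\subsection{Algebraic facts}

Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\Ric=\Ric(S)$, and let $s=\scal(S)$. If $n\ge5$ and $S\in C_{PIC}$, then
\begin{equation}\label{basic}
|S|\le Cs,\qquad\lambda_n\le s/2,\qquad\lambda_1+\lambda_2+\lambda_3\ge0;
\end{equation}
see \cite[Appendix A]{Br19} and \cite[Section 2]{BT}. For small $b\ge0$ put $a=b+\frac{n-2}2b^2$ and
\[
l_b(S)=S+b\,\Ric\wedge\id+\tfrac1n(a-b)\,s\,\id\wedge\id .
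\]
If $R'=Q(R)$, then $S=l_b^{-1}(R)$ satisfies $S'=Q(S)+D(S)$. By \cite{BW} (see also \cite[Section 2]{Chen}),
\begin{align}
D(S)&=2a\,\Ric\wedge\Ric+2b^2\,\Ric_0^2\wedge\id+c_b|\Ric_0|^2\,\id\wedge\id,\label{D}\\
\Ric'&=2\,S*\Ric-4b\,\Ric^2+c_b'\,s\,\Ric+\psi\,\id,\label{Ric}\\
s'&\ge 2s^2/n.\label{s}
\end{align}
Here $\Ric_0$ is the tracefree Ricci tensor and $(S*\Ric)_{ik}=\sum S_{ipkq}\Ric_{pq}$. The coefficients satisfy $c_b\ge b^2/n$, $0\le c'_b\le Cb$ and $\psi\ge cb^2s^2$, with $c,C>0$ depending only on $n$.

\begin{lemma}[Wilking \cite{Wi}; cf.\ Lemma 3.8 of \cite{Br19}]\label{wilking}
Let $T\geq0$ be a symmetric form on $\Lambda^2\R^n$. If $\varphi$ minimizes $(S-T)(\cdot)$ on its $SO(n,\mathbb C)$-orbit, then $S^\#(\varphi)\ge0$.
\end{lemma}

\begin{theorem}\label{families}
There are continuous one-parameter families of transversal cones with the following properties.
\begin{enumerate}
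\item (Brendle--Tsiamis \cite{BT}, extending \cite{Br19,Chen,Cho}; $n\geq5$.) Every cone whose nonzero elements satisfy $\iso>0$ and $\lambda_1+\lambda_2>0$ lies in some member of the family. The intersection of the members lies in $C_{PIC1}$.
\item (Brendle--Schoen \cite{BS}; $n\ge4$.) Every cone whose nonzero elements are interior to $C_{PIC2}$ lies in some member of the family. The intersection of the members is the ray through $I$.
\end{enumerate}
\end{theorem}

\subsection{Local tools for the Ricci flow}

All orbifolds in this paper have isolated singular points. We use comparison geometry, the maximum principle, and Shi's existence theorem and derivative estimates \cite{Shi} on such orbifolds. The usual proofs apply in uniformizing charts. The \emph{depth} of a point is the supremum of the radii of the relatively compact balls about it.

We often use Hamilton's \emph{distortion estimate} \cite[Section 17]{Ha95}: if $|\Rm|\le K$ along the minimizing geodesics from $x$ to $y$, then $\partial_td_t(x,y)\ge-C\sqrt K$.

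\begin{lemma}[Hochard {\cite[Corollaire IV.1.2]{Ho}} and Shi \cite{Shi}]\label{extend}
There are $\eta,C_0>0$ depending only on $n$ such that the following holds. If $|\Rm|\le K$ on $(N,g)$, then some open subset of $N$ carries a complete conformal metric $\hat g\ge g$ that agrees with $g$ at all points of depth at least $2K^{-1/2}$. The complete Ricci flow from $\hat g$ exists for time $\eta/K$ and satisfies $|\Rm|\le C_0K$.
\end{lemma}

We take $\eta$ small. In particular, the metric changes by at most a factor $2$ during this flow.

\begin{lemma}\label{step}
Let $g(t)$, $0\le t\le m/K$, be a Ricci flow with $|\Rm|\le K$ on a relatively compact ball $B_0(x,d)$. Let $v\le mK$ be continuous, with $v\le0$ at $t=0$. Suppose that $(\partial_t-\Delta)v\le mKv$ in the barrier sense wherever $v>0$. Then $v(x,t)\le CKe^{-cd\sqrt K}$, where $c,C$ depend only on $n$ and $m$. The same holds on any shorter time interval.
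\end{lemma}

\begin{proof}
Scale so that $K=1$. The balls $B_t(x,cd)$ lie in $B_0(x,d)$. Laplacian comparison and the distortion estimate give $(\partial_t-\Delta)\cosh d_t(x,\cdot)\ge-C\cosh d_t(x,\cdot)$. Now compare $v$ with $2me^{(C+m+1)t-cd}\cosh d_t(x,\cdot)$ on these balls.
\end{proof}

\section{Construction of the pinching cones}

\subsection{Definition of the cones}

From now on $n\geq5$. Let $\Cyl$ denote the curvature tensor of $S^{n-1}\times\R$, with an arbitrary axis. We may assume $\theta$ so small that $\Cyl$ is $\theta$-pinched. For $s>0$ put
\[
\ell=\max\{0,-\lambda_1-\lambda_2\},\qquad\Psi=b^{1/3}\ell^{3/2}s^{-1/2}.
\]
Both are convex functions of $S$.

\begin{definition}\label{defE}
For $\omega\ge1$ and small $b>0$, let $\mathcal E$ consist of $0$ and of all $S$ with $s>0$ for which there is a symmetric form $T$ on $\Lambda^2\R^n$ such that:
\begin{enumerate}
\item $T\ge0$;
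\item $(S-T)(\varphi)\ge\Psi$ for every isotropic $\varphi$ with $|\varphi|=1$;
\item in every orthonormal basis, the matrix $\left(\begin{smallmatrix}\omega s&\gamma\\ \gamma&\tau\end{smallmatrix}\right)$ is positive semidefinite, where
\[
\gamma=\Ric_{22}-\Ric_{11},\qquad \tau=\sum_{p\ge3}(T_{1p1p}+T_{2p2p}).
\]
\end{enumerate}
We put $C_\theta=l_b(\mathcal E)$, with $\omega$ and $b$ to be chosen in terms of $\theta$.
\end{definition}

The tensor $T$ and condition 3 come from \cite{Br19,Chen}. The new feature is the term $\Psi$, which replaces their lower bound for $\lambda_1+\lambda_2$.

The set $\mathcal E$ is convex and lies in $C_{PIC}$. Averaging condition 2 gives $\mathrm{tr}\,T\le\mathrm{tr}\,S$, so $\mathcal E$ is closed.

\begin{theorem}\label{cone}
If $\omega$ is large in terms of $n$ and $\theta$, and $b$ is then small, $C_\theta$ is a transversal cone. It contains all $\theta$-pinched tensors, and $\iso>0$ on $C_\theta\setminus\{0\}$.
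\end{theorem}

\subsection{Elementary lemmas}

In the next two lemmas $S\in\mathcal E$, $s=1$, and $b$ is small in terms of $n$ and $\omega$. The constants $c,C$ depend only on $n$.

\begin{lemma}\label{ric2}
Let $e_1,e_2$ be orthonormal eigenvectors for $\lambda_1,\lambda_2$. If $\lambda_1+\lambda_2\le0$, then $(\Ric_{11}+\Ric_{22})'\ge cb^2-Cb\ell$.
\end{lemma}

\begin{proof}
We follow the computation in \cite[Section 3]{Br19}. Extend $e_1,e_2$ to an eigenbasis. For $p\ge3$ put
\[
w_p=\lambda_p-\tfrac12(\lambda_1+\lambda_2)\geq\gamma/2\geq0,\qquad u_p=(S-T)_{1p1p}+(S-T)_{2p2p}.
\]
Condition 2 gives $u_p+u_q\ge0$ for $p\ne q$. By \eqref{basic} and $\lambda_1+\lambda_2\le0$, each $w_p$ is at most the sum of the others. Hence $\sum u_pw_p\ge0$. Conditions 1 and 3 now give
\[
(S*\Ric)_{11}+(S*\Ric)_{22}=\sum_{p\ge3}(S_{1p1p}+S_{2p2p})w_p+\tfrac12\ell^2\ge\frac{\tau\gamma}2\ge\frac{\gamma^3}{2\omega}.
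\]
By \eqref{Ric}, the derivative is at least $\gamma^3/\omega-2b\gamma^2-Cb\ell+cb^2$. Finally $\gamma^3/\omega-2b\gamma^2\ge-2\omega^2b^3$, which is absorbed by $cb^2$.
\end{proof}

\begin{lemma}\label{Dlow}
For every unit isotropic $\varphi$ we have $D(S)(\varphi)\ge cb^2-Cb\ell$.
\end{lemma}

\begin{proof}
Choose the frame representing $\varphi$ so that $\Ric(e_1+ie_2,e_3-ie_4)=0$. Then $(\Ric\wedge\Ric)(\varphi)$ is a positive multiple of $(\Ric_{11}+\Ric_{22})(\Ric_{33}+\Ric_{44})$. Both factors lie in $[-\ell,C]$, so the first term of \eqref{D} is at least $-Cb\ell$. The second term is nonnegative. If $|\Ric_0|\ge\frac1{2n}$, the third is at least $cb^2$. Otherwise both factors are at least $\frac1n$, and the first term is at least $cb$.
\end{proof}

\subsection{Proof of Theorem \ref{cone}}

Let $S,T$ be as in Definition \ref{defE}, with $s=1$, and put $T'=S^2+b^3I$. We show that each constraint has strictly positive right derivative in the direction $(S',T')$ wherever it is active. Then $S+hS'$ is interior to $\mathcal E$ for small $h>0$, which gives transversality.

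Condition 1 is immediate, since $T'>0$.

For condition 2, Lemma \ref{ric2} gives $\ell'\le Cb\ell$ when $\ell>0$. Together with \eqref{s} this yields $\Psi'\le-\Psi/(2n)$, which also holds when $\ell=0$. Suppose that $(S-T)(\varphi)=\Psi$. Lemma \ref{wilking}, applied with $T+\Psi I$, gives $S^\#(\varphi)\ge0$. Therefore
\[
\big((S-T)(\varphi)-\Psi\big)'\ge cb^2-Cb\ell-b^3+\frac{\Psi}{2n}.
\]
This is positive for small $b$, because $b\ell=b^{1/9}\Psi^{2/3}(b^2)^{1/3}\le b^{1/9}(\Psi+b^2)$.

For condition 3, let $W=\sum_{p\ge3}\sum_{k,l}(S_{1pkl}^2+S_{2pkl}^2)$, so that $\tau'>W$. By the Bianchi identity, a tensor with $W=0$ is invariant under exchanging $e_1$ and $e_2$. So the quadratic form $S\mapsto\gamma'$ vanishes on the subspace $\{W=0\}$, and hence $|\gamma'|\le C\sqrt W$. By \eqref{s}, the derivative of the matrix is positive definite once $\omega\ge nC^2$.

Next let $R$ be $\theta$-pinched. For small $b$, the tensor $S=l_b^{-1}(R)$ satisfies $S(\varphi)\ge\theta s/8$ for unit isotropic $\varphi$. Take $T=\theta sI/16$. Condition 3 holds for $\omega\geq C/\theta$, and condition 2 holds because $\Psi\le Cb^{1/3}s$. So $R\in C_\theta$.

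Finally, \eqref{basic} and $a>b$ give $\iso(l_b(S))>0$ for $S\in C_{PIC}\setminus\{0\}$.\hfill$\square$

\subsection{The limiting cone and the pinching functions}

Call a cone $X$ \emph{tight} if it has the following property. Whenever a linear functional $\xi$ is nonnegative on $X$ and vanishes somewhere on $X\setminus\{0\}$, there is $R\in X\setminus\{0\}$ with $\xi(R)=0$ and $\xi(Q(R))\le0$.

Away from $0$, a tight cone cannot touch the boundary of a transversal cone containing it. So if it lies in one member of a continuous family of transversal cones, it lies in all of them. This is an algebraic form of the argument used for ancient solutions in \cite{CL}.

\begin{lemma}[cf.\ {\cite{Br08} and \cite[Lemma 4.2]{BCRW}}]\label{pic2}
In any dimension at least $4$, and for small $b\ge0$, a tight cone $X\subset l_b(C_{PIC1})$ lies in $l_b(C_{PIC2})$.
\end{lemma}

\begin{proof}
Let $Y=l_b^{-1}(X)$. Put $\kappa(\varphi)=|\langle\varphi,\varphi\rangle|$, using the complex bilinear product. This function is constant on orbits of the complex orthogonal group, and it equals $(1-\lambda^2)(1-\mu^2)$ on \eqref{phi}.

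For $S\in Y$ and a fixed frame, $S(\varphi)$ is a polynomial in $(\lambda,\mu)$ with coefficients $O(s)$. It is nonnegative at $(1,\lambda+\mu-1)$ and at $(\lambda+\mu-1,1)$. Interpolation between these points gives $S(\varphi)\ge-Cs(1-\lambda)(1-\mu)$. So there is a least $k\ge0$ such that $S(\varphi)+k\kappa(\varphi)s\ge0$ for all $S\in Y$ and all decomposable $\varphi$.

Suppose that $k>0$, and take $k'<k$ close to $k$. Let $\eps>0$ be least such that
\[
\xi_\varphi(S):=S(\varphi)+(k'\kappa(\varphi)+\eps)s\ge0
\]
on $Y$ for all unit decomposable $\varphi$. Fix $\varphi$ for which $\xi_\varphi$ has a nontrivial zero. Then $\eps\le(k-k')\kappa(\varphi)$.

Let $S$ be any zero with $s=1$. Then $\varphi$ minimizes $S+\eps I$ on its orbit, so $Q(S+\eps I)(\varphi)\ge0$ by Lemma \ref{wilking}. Also $D(S)\ge0$, since $\Ric\ge0$. By \eqref{s},
\[
\xi_\varphi(S')\ge-C\eps+ck'\kappa(\varphi)>0.
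\]
This contradicts tightness, so $k=0$.
\end{proof}

\begin{proposition}\label{tight}
Let $X\subset C_\theta$ be a tight cone containing $\Cyl$. Then $X\subset C_{PIC2}$. Every $R\in X$ whose Ricci tensor has a kernel is a multiple of $\Cyl$.
\end{proposition}

\begin{proof}
Let $m$ be the maximum of $-(\lambda_1+\lambda_2)/s$ on $l_b^{-1}(X)\setminus\{0\}$, and suppose that $m\ge0$. At each zero of $\Ric_{11}+\Ric_{22}+ms$ with $s=1$, the derivative of this functional is at least $cb^2-Cbm+2m/n>0$, by Lemma \ref{ric2}. This contradicts tightness. Hence $m<0$, and the nonzero elements of $X$ also have two-positive Ricci tensor. Theorem \ref{families}(1) gives $X\subset C_{PIC1}$, and Lemma \ref{pic2} with $b=0$ gives $X\subset C_{PIC2}$.

Since sectional curvatures are nonnegative, an element of $X$ with $\Ric_{nn}=0$ has the form $\bar R\oplus0$. The tensors $\bar R$ form a cone $\bar X$ in dimension $n-1$. We claim that $\bar X$ is tight.

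Let $\xi\geq0$ on $\bar X$ have a nontrivial zero. Extend $\xi$ to dimension $n$ by restricting tensors to $e_n^\perp$. For $j\in\mathbb N$, let $m_j\ge0$ be least such that
\[
\xi_j=\xi+j\,\Ric_{nn}+m_j\,\scal\ge0\quad\text{on }X.
\]
There is $R_j\in X$ with $\scal(R_j)=1$, $\xi_j(R_j)=0$ and $\xi_j(Q(R_j))\le0$. Both $R_j$ and $Q(R_j)$ have nonnegative Ricci tensor. Hence $\xi(R_j)\le0$, $\xi(Q(R_j))\le0$ and $\Ric(R_j)_{nn}\le C/j$. A limit of the $R_j$ proves the claim.

As $\iso(\bar R\oplus0)>0$, the set $\bar X\setminus\{0\}$ is interior to $C_{PIC1}$. So $\bar X\subset l_{\bar b}(C_{PIC1})$ for a small $\bar b>0$. By Lemma \ref{pic2}, $\bar X\subset l_{\bar b}(C_{PIC2})$, and therefore $\bar X\setminus\{0\}$ is interior to $C_{PIC2}$. By Theorem \ref{families}(2), $\bar X$ is the ray through $I$.
\end{proof}

Let $C_{\min}$ be the smallest cone that contains $\Cyl$ and is invariant under $R'=Q(R)$. Its span contains all conformally flat tensors. It also contains $Q$ of a sum of two cylinders with orthogonal axes, and this tensor has nonzero Weyl part. The Weyl representation is irreducible, so $C_{\min}$ has nonempty interior. By averaging, \emph{$I$ is an interior point of $C_{\min}$}.

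\begin{theorem}\label{functions}
There are a tight cone $X$ with $C_{\min}\subset X\subset C_\theta$, and a sublinear $O(n)$-invariant function $f\ge0$ vanishing on $C_\theta$, with the following property. For each $\mu>0$ there is a sublinear $O(n)$-invariant function $F\ge f$, vanishing on $X$, such that
\begin{equation}\label{dist}
\dist(R,X)\le\mu|R|+C_\mu F(R).
\end{equation}
Along every Ricci flow, in the barrier sense,
\begin{equation}\label{evol}
(\partial_t-\Delta)f\le Cf^2,\qquad\text{and}\qquad(\partial_t-\Delta)F\le-2F^2\quad\text{wherever }F>f.
\end{equation}
\end{theorem}

\begin{proof}
For linear functionals $\xi_1,\dots,\xi_m$, put $X_0=C_\theta$ and
\[
X_j=\{R\in X_{j-1}:\xi_j(gR)\ge0\text{ for all }g\in O(n)\}.
\]
Call the list a \emph{chain} if $\xi_j(Q(R))>0$ for all $R\in X_{j-1}\setminus\{0\}$ with $\xi_j(R)\le0$. By induction, each $X_j$ is then invariant under the ODE. It contains $\Cyl$, because $Q(\Cyl)$ is a positive multiple of $\Cyl$. So it contains $C_{\min}$. The concatenation of two chains is a chain. Let $X$ be the intersection of the final cones $X_m$ of all chains.

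Suppose that a functional $\xi$ violates tightness of $X$. For small $\eps>0$, the functional $\xi_\eps=\xi-\eps\,\scal$ satisfies $\xi_\eps(Q(R))>0$ for all $R\in X\setminus\{0\}$ with $\xi_\eps(R)\le0$. By compactness, the same holds on the final cone of some chain. Appending $\xi_\eps$ to this chain gives $\xi_\eps\ge0$ on $X$, which is false. So $X$ is tight.

Let $f(R)=\min\{\lambda\ge0:R+\lambda I\in C_\theta\}$. Where $f>0$, it is the maximum of $-\xi(R)$ over all $\xi\ge0$ on $C_\theta$ with $\xi(I)=1$. For a maximizing $\xi$ put $S=R+fI$. Transversality and compactness give $\xi(Q(S))\ge c|S|^2$. Thus
\[
\xi(Q(R))\ge c|S|^2-Cf|S|-Cf^2\ge-C'f^2,
\]
and $-\xi(\Rm)$ is the required barrier for $f$.

Given $\mu$, choose a chain with $\dist(R,X)<\mu|R|$ on $X_m\setminus\{0\}$. Put $f_0=f$, and $f_j(R)=\max\{0,\max_g(-\xi_j(gR))\}$ for $j\geq1$. By compactness there is $c_j\in(0,1)$ with this property: if $f_j(R)>0$ and $f_i(R)\le c_jf_j(R)$ for all $i<j$, then $\xi_j(Q(gR))\ge c_jf_j(R)^2$ for each maximizing $g$.

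Set $B_0=1$, $B_j=2B_{j-1}/c_j$ and $F=\max_jf_j/B_j$. If $F>f$, the maximum is attained at some $j\ge1$, and the property applies. It gives $(\partial_t-\Delta)F\le-c_jB_jF^2\le-2F^2$. The zero set of $F$ is $X_m$, so \eqref{dist} follows by compactness.
\end{proof}

\section{Construction of the necks}

From now on $X$ is the cone of Theorem \ref{functions}, and constants may depend on $\theta$.

\subsection{Definition of the surgery}

Put $r(y)=\big((n-1)(n-2)/\scal(y)\big)^{1/2}$, with $r(y)=\infty$ if $\scal(y)\leq0$. An \emph{$\eps$-neck of radius $r$} is an embedding of $S^{n-1}/\Gamma\times[-1/\eps,1/\eps]$, with $\Gamma$ acting freely, under which $r^{-2}g$ is at $C^2$-distance less than $\eps$ from the product metric. We write $z$ for the last coordinate. A point $y$ is the \emph{center} of an $\eps$-neck if it lies in the part $\{|z|<1\}$ of an $\eps$-neck of radius $r(y)$.

\begin{lemma}[cf.\ Hamilton \cite{Ha97}]\label{surgery}
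There is $H=H(n)$ such that the following holds for small $\delta$. The half $\{z>0\}$ of a $\delta$-neck of radius $1$ carries a metric $\tilde g\le Cg$, equal to $g$ on $\{z\ge H\}$, such that:
\begin{enumerate}
\item $\tilde g$ extends smoothly when $\{z=0\}$ is coned off;
\item at each point, in suitable frames, $\Rm_{\tilde g}\in\alpha\Rm_g+C_{\min}$ for some $\alpha\in[0,1]$;
\item $\scal_{\tilde g}\ge\scal_g$ and $|\Rm_{\tilde g}|\le C$;
\item on $\{z\ge c\}$, the metric $\tilde g$ and its inverse are bounded in $C^2$ in terms of $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=H-z$ and $h=e^{-1/x}$ for $0<x\leq x_0$. Since $h,h'=o(h'')$ as $x\to0$, the curvature of $e^{-2h}g$ is
\[
\Rm_g+h''(dx^2\wedge g+E)=(1-h'')\Rm_g+h''(I+E'),
\]
where $E,E'$ are small if $x_0,\delta$ are small. Then $I+E'$ is interior to $C_{\min}$, which gives 2 and 3 on this part.

On $[x_0/2,x_0]$, interpolate between $g$ and the product metric. For $\delta=0$ the resulting curvature is interior to $C_{\min}$, and its scalar curvature exceeds that of the cylinder. So 2 and 3 persist for small $\delta$.

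Near $x_0$ the metric is now a warped product $du^2+w(u)^2g_{S^{n-1}}$ with $w$ decreasing. Regard $P=1-w_u^2$ as a function of $w$. The tangential and radial curvatures are $k_1=P/w^2$ and $k_2=P_w/(2w)$, and $k_1>1>k_2>0$ at $x_0$. Continue $P$ to $w=0$ so that $0\le wP_w/P\le2$, with $wP_w/P=2$ near $w=0$. The metric closes up with constant curvature, and $k_1$ does not decrease toward $w=0$. Its curvature is $k_2I+(k_1-k_2)\Cyl\in C_{\min}$. Finally, reparametrize so that $z$ is the distance to the cone point near that point.
\end{proof}

\emph{Surgery} on a $\delta$-neck of radius $r$ means cutting along $\{z=0\}$ and applying the rescaled lemma to both halves. The two added points are \emph{tips}. A \emph{cap} of radius $r$ is a tip together with the adjacent set $\{0<|z|\le H+10\}$.

By sublinearity, surgery does not increase $f$, $F$ or $\dist(\Rm,X)$. After surgery, a shortest path between points outside the caps avoids $\{|z|\le H\}$. So surgery does not decrease the distance between such points. It decreases other distances by at most $C$ times the largest radius used.

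Write $e(p;q,q')=d(q,p)+d(p,q')-d(q,q')$. A \emph{$\beta$-pentagon} is a set of five points with $e\geq\beta$ on every triple of distinct points. The diameter of $S^{n-1}/\Gamma$ has a positive lower bound depending only on $n$ \cite{Gre}. So $S^{n-1}/\Gamma\times\R$ contains an isometric copy of a flat strip of definite width. Hence there is $\beta=\beta(n)>0$ such that, for small $\delta$, every $\delta$-neck of radius $1$ contains a $\beta$-pentagon of diameter at most $\frac12$ within distance $5$ of its center. We now fix $\delta=\delta(n)$, small also in terms of $H$.

\begin{definition}
A \emph{$\rho$-flow} consists of finitely many Ricci flows on orbifolds $V_k\times[t_k,t_{k+1}]$, covering the time interval $[-\rho^{10},0]$, such that:
\begin{enumerate}
\item The initial slice of $V_{k+1}$ is an open subset of the result of surgery on disjoint $\delta$-necks in the final slice of $V_k$. Its points come from points of depth at least $\rho^{10}$ in that slice, and its caps have radius in $[\rho/4,\rho]$.
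\item $|\Rm|\le4C_0$ and $\dist(\Rm,X)\le\rho^{-10}$.
\item On each time interval the metric changes by at most a factor $2$, and the last interval has length at least $\eta/2$.
\end{enumerate}
No surgery has been done at time $0$.
\end{definition}

All points considered below have depth at least $\rho^8$, so the incompleteness of the slices plays no role. The main result of this section is the following.

\begin{theorem}\label{cutting}
For every large $\rho$ there are $\mu_0,\tau_0>0$ with the following property. The final slice $V$ of a $\rho$-flow contains a locally finite family of disjoint $\frac\delta2$-necks, of radius at most $\rho$, such that the following holds after surgery on each of them at an arbitrary level $z_0\in[0,1]$.

Let $x$ have depth at least $2\rho^{10}$ in $V$. Suppose that after surgery $|\Rm|(x)>1$, or that $x$ lies in a cap of radius less than $\rho/2$. Let $Z$ be the component of $x$. Then:
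\begin{enumerate}
\item $Z$ is compact, with diameter at most $100\rho^2$.
\item If the Ricci flow starting from $Z$ satisfies $\dist(\Rm,X)\le\mu_0$ for time $\tau_0$, then $Z$ is diffeomorphic to a quotient of $S^n$ or $S^{n-1}\times\R$ by isometries.
\end{enumerate}
\end{theorem}

\subsection{Lemmas on limits}

We pass to subsequences freely. A sequence of pointed orbifolds $(N_i,x_i)$ is \emph{admissible} if, for every $R$, the ball $B(x_i,R)$ is relatively compact for large $i$ and $\dist(\Rm,X)\to0$ uniformly on it. Toponogov's theorem then applies with an error tending to zero.

An admissible sequence is \emph{regular} if the curvature and all its derivatives are bounded on each such ball. It is \emph{straight} if there are points $q_i^\pm$ with $d(x_i,q_i^\pm)\to\infty$ and $e(x_i;q_i^-,q_i^+)\to0$. In that case, move $q_i^\pm$ toward $x_i$ along minimizing geodesics, so that their distances diverge slowly. Hinge comparison at $x_i$ then gives
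\begin{equation}\label{excess}
e(\,\cdot\,;q_i^-,q_i^+)\to0\quad\text{uniformly at bounded distance from }x_i.
\end{equation}

For a regular sequence, pull the metric back to a ball of fixed small radius by the exponential map at a point within bounded distance of $x_i$. The smooth limits obtained in this way are the \emph{local limits}. Any two base points are joined by a chain of boundedly many overlapping balls. So a property that propagates within each local limit propagates to all of them.

\begin{lemma}\label{dich}
Suppose that a regular sequence consists of final slices of Ricci flows which satisfy the same bounds on a fixed time interval. If $\scal(x_i)\ge c>0$, then either all local limits are strictly PIC2, or all are locally isometric to one round cylinder.
\end{lemma}

\begin{proof}
By the strong maximum principle, all local limits have $\scal>0$. So they are strictly PIC and weakly PIC2. If the curvature of such a flow lies on $\partial C_{PIC2}$ at some point, the flow locally splits off a line \cite[Proposition 6.6]{Br19}. By Proposition \ref{tight} and Schur's lemma, it is then locally a round cylinder.
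\end{proof}

\begin{lemma}\label{line}
If $(N_i,x_i)$ is regular and straight, and $\scal(x_i)\ge c>0$, then $x_i$ is the center of an $\eps_i$-neck with $\eps_i\to0$.
\end{lemma}

\begin{proof}
On each local limit, the functions $d(\cdot,q_i^\pm)-d(x_i,q_i^\pm)$ converge to concave functions. Their sum is zero by \eqref{excess}, so they are affine, with unit gradient. By Proposition \ref{tight} and Schur's lemma, all local limits are round cylinders of one radius. Normalize it to be $1$.

On a fixed large ball, mollify $d(\cdot,q_i^+)-d(x_i,q_i^+)$ using the exponential map. We obtain functions $z_i$ with $|\nabla z_i|\to1$ and $\nabla^mz_i\to0$ for $m\ge2$. In particular, the ball contains no singular point. Let $\Sigma_i$ be the component through $x_i$ of a level set of $z_i$. Its sectional curvatures tend to $1$, so it is compact by Myers' theorem. By Klingenberg's injectivity radius estimate, its universal cover converges smoothly to $S^{n-1}$.

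Take an orthonormal basis for the first $n$ nonconstant eigenfunctions of this cover. After radial projection it gives a diffeomorphism to $S^{n-1}$. The pulled-back round metric is canonical, so it descends to $\Sigma_i$, and it is smoothly close to the induced metric. The flow of $\nabla z_i/|\nabla z_i|^2$ now gives the neck.
\end{proof}

\begin{lemma}\label{thin}
Let $(N_i,x_i)$ be admissible, and let $x_i$ be the center of an $\eps_i$-neck with $\eps_i\to0$ and $r(x_i)\to0$. Then for any $\beta',R>0$ and large $i$, the ball $B(x_i,R)$ contains no $\beta'$-pentagon.
\end{lemma}

\begin{proof}
We may assume $r(x_i)/\eps_i\to0$. Consider minimizing geodesics from $x_i$ to $p$ and $q$ that leave the neck through the same end. At parameter $s=r(x_i)/(2\eps_i)$ they are at distance $o(s)$ from each other. Monotonicity of comparison angles gives $d(p,q)=|d(x_i,p)-d(x_i,q)|+o(1)$. This also holds if $p$ or $q$ lies in the neck. Among five points, three satisfy this relation pairwise, and then one of their excesses is $o(1)$.
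\end{proof}

\begin{lemma}\label{ancient}
Let $(N,g(t))$, $t\le0$, be a complete ancient solution on a noncompact manifold. Suppose that it has bounded curvature, is strictly PIC2, and satisfies $\Rm\in X$. Let $o\in N$. Then at time $0$ there are points $y_j$ such that:
\begin{enumerate}
\item the sequence $(N,r(y_j)^{-2}g(0),y_j)$ is regular, and $d(o,y_j)/r(y_j)\to\infty$;
\item $d(o,y_{j+1})\geq2d(o,y_j)$, and the comparison angle at $y_j$ between $o$ and $y_{j+1}$ tends to $\pi$.
\end{enumerate}
In particular the sequence is straight, so $g(0)$ has $\eps$-necks for every $\eps>0$.
\end{lemma}

\begin{proof}
Suppose first that $d(o,\cdot)^2\scal$ is unbounded at time $0$. Point picking \cite[Section 22]{Ha95} gives points $y_j$ with $d(o,y_j)/r(y_j)\to\infty$ and $\scal\le4\scal(y_j)$ on $B(y_j,jr(y_j))$. The Harnack inequality \cite{Br09} extends this bound to earlier times, and Shi's estimates give 1. Statement 2 holds for a sparse subsequence along which the directions from $o$ to $y_j$ converge.

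It remains to exclude $\scal\le C/d(o,\cdot)^2$. By the theorem of Gromoll and Meyer, $N$ is diffeomorphic to $\R^n$, and each time slice has injectivity radius at least $c(\sup\scal)^{-1/2}$. We use the following observation.

\smallskip
$(*)$ \emph{A complete metric on $\R^n$ with $|\Rm|\le C/d(o,\cdot)^2$ admits no sequence of spheres $\Sigma_j$ enclosing $o$ with $d(o,\Sigma_j)\to\infty$ and $\mathrm{diam}\,\Sigma_j/d(o,\Sigma_j)\to0$.}
\smallskip

Indeed, after rescaling, $\Sigma_j$ is a set of small diameter at the center of a ball of bounded curvature that misses $o$. By \cite{GMR,CFG} it lies in an aspherical open subset of that ball. So it is null-homotopic in $\R^n\setminus\{o\}$, which is false.

\emph{Case 1: $|t|\,\scal$ is bounded.} Apply Perelman's noncollapsing theorem \cite[Theorem 26.2]{KL} from time $-T$ at scale $\sqrt T$, and let $T\to\infty$. The solution is $\kappa$-noncollapsed on all scales. By the classification of noncompact $\kappa$-solutions that are uniformly PIC and weakly PIC2 \cite{BN}, it is the Bryant soliton. Its curvature then decays only linearly, a contradiction.

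\emph{Case 2: $|t|\,\scal$ is unbounded.} Rescale at points that almost maximize $|t|(t+j)\scal$ on $N\times[-j,0]$. As in \cite[Section 16]{Ha95}, we get a noncompact eternal limit whose scalar curvature attains its maximum. We claim that this limit has $\eps$-necks for all $\eps$.

The claim is clear if the limit is locally a cylinder. Otherwise it is strictly PIC2, and by \cite{Br09} it is a steady gradient soliton, $\Ric=\nabla^2h$. The potential $h$ is strictly convex, and it has a minimum where $\scal$ is largest. In time $s$, the flow of $\nabla h$ carries a level sphere of $h$ to distance at least $cs$. If the curvature decayed quadratically, these spheres would have bounded diameter, contrary to $(*)$. So the first paragraph applies to the soliton and proves the claim.

Hence, for each $\eps$, some time slice of $N$ has an $\eps$-neck. All rays from its center leave through the same end, so their comparison angles are $O(\eps)$. By the distortion estimate, the asymptotic cone of $N$ does not depend on time. It is therefore a ray. A Busemann function of $g(0)$ is then convex and asymptotic to $d(o,\cdot)$, and its level spheres contradict $(*)$.
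\end{proof}

\begin{lemma}\label{blowup}
Let $(x_i,t_i)$ be points of $\rho_i$-flows, with $\rho_i\to\infty$, $t_i\geq-\rho_i^9$, depth at least $\rho_i^8$, and $\rho_i^2|\Rm|(x_i,t_i)\to\infty$. Rescale so that $|\Rm|(x_i,t_i)=1$. Suppose there is $C$ such that, for every $D$ and large $i$, we have $|\Rm|\le C$ on $B_{t_i}(x_i,D)$ traced backward for time $D$ or until it first meets a cap. Then one of the following holds at time $t_i$.
\begin{enumerate}
\item The components of the points $x_i$ are compact, with bounded diameter.
\item For each $\eps>0$ there is $D$ such that, for large $i$, the ball $B(x_i,D)$ contains the center of an $\eps$-neck of radius at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{No caps occur.} Suppose that the ball of radius $D$ meets a cap within time $D$. Then so does the ball of any fixed radius $D'>D$. The radius of the cap tends to infinity, so at that moment $|\Rm|=o(1)$ on the larger traced ball. Lemma \ref{step} gives $1\le o(1)+C(D)e^{-c(D)D'}$, which is false for large $D'$.

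So the flows are smooth on larger and larger parabolic balls. Assume that 1 fails. For each $j$ we shall find points, at distance from $x_i$ and with $r$ bounded independently of $i$, such that every diagonal sequence with $i\ge i(j)$ is regular and straight after rescaling. Lemma \ref{line} then gives 2. In the cylindrical case of Lemma \ref{dich}, take the points at distance $j$ along long minimizing geodesics from $x_i$.

\emph{The strictly PIC2 case.} We adapt the injectivity radius argument of \cite[Section 25]{Ha95}. Put $b_i=s_i-d(\cdot,N_i\setminus B(x_i,s_i))$, where $N_i$ is the time slice and $s_i\to\infty$ slowly. The Gromov--Hausdorff limit is a noncompact space of nonnegative curvature. The limit of $b_i$ dominates the Busemann functions of all rays from the base point, so its sublevel sets are compact.

Thus for fixed $a>0$ the component $U_i$ of $\{b_i<a\}$ through $x_i$ has bounded diameter, and it contains $B(x_i,a)$. The sectional curvature has a positive lower bound on each fixed ball. The second variation formula therefore shows that $e^{b_i}$ is strictly convex on $U_i$ for large $i$.

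On the orbifold universal cover $\tilde U_i$, any two points are joined by a geodesic. So the lifted function has one minimum point $\tilde p_i$ and no other critical point, and there is no geodesic loop at $\tilde p_i$. An isolated singular point is critical, so $\tilde U_i\setminus\{\tilde p_i\}$ is a manifold, and it retracts onto the link of $\tilde p_i$. Since $\tilde U_i$ is simply connected as an orbifold, $\tilde p_i$ is a smooth point too. The injectivity radius at $\tilde p_i$ is bounded below, and the deck group fixes $\tilde p_i$.

Let $a\to\infty$ slowly. The lifted flows converge to a complete noncompact ancient solution with base point $o=\lim\tilde p_i$. It lives on $\R^n$ and is not flat, so by Lemma \ref{dich} it is strictly PIC2 at all times. Take the points $y_j$ of Lemma \ref{ancient} and project their approximations to $U_i$. The projection preserves distances to $\tilde p_i$ and does not increase other distances. So the projected points are still straight.
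\end{proof}

\subsection{Continuation of necks}

\begin{proposition}\label{improve}
Let $y_i$ be points of depth at least $\rho_i^9$ in the final slices of $\rho_i$-flows, with $\rho_i\to\infty$. Suppose that $y_i$ is the center of a $\delta$-neck with $r(y_i)\le\rho_i$. Suppose also that it is the midpoint of a minimizing segment whose length, divided by $r(y_i)$, tends to infinity. Then $y_i$ is the center of an $\eps_i$-neck with $\eps_i\to0$.
\end{proposition}

\begin{proof}
Rescale so that $r(y_i)=1$. All caps then have radius at least $\frac14$. By Lemma \ref{line}, it suffices to prove regularity.

Choose a $\beta$-pentagon near $y_i$ as above, and let $p$ be one of its points. Let $(s_i,0]\subset(-1,0]$ be the largest interval on which the five points lie in no cap and their mutual distances stay within $\beta/4$ of their final values. On this interval they form a $\frac\beta4$-pentagon.

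\smallskip
\textbf{Claim 1.} \emph{For every $R$ and large $i$, we have $|\Rm|\le C(R)/(t-s_i)$ on $B_t(p,R)$ for $t\in(s_i,0]$.}

Suppose not. Perelman's point picking \cite[Section 10.1]{Pe} gives points $(x_i,t_i)$ with $d_{t_i}(x_i,p)\le R+1$, numbers $K_i=|\Rm|(x_i,t_i)\to\infty$, and numbers $D_i\to\infty$ with $t_i-D_i/K_i>s_i$. They satisfy $|\Rm|(x,t)\le4K_i$ whenever
\[
t_i-D_i/K_i\le t\le t_i,\qquad d_t(x,p)\le d_{t_i}(x_i,p)+D_iK_i^{-1/2}.
\]
Trace points near $x_i$ backward until they meet a cap. Their distance from $p$ grows at a rate at most $C\sqrt{K_i}$, and does not grow across surgeries. So Lemma \ref{blowup} applies.

At the original scale, either the component of $p$ has diameter tending to $0$, or there are $\eps_i$-necks at bounded distance from $p$ with $\eps_i$ and radius tending to $0$. The first alternative contradicts the existence of the pentagon. So does the second, by Lemma \ref{thin}. This proves Claim 1.

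\smallskip
Now consider points at bounded distance from $p$ that avoid the caps during a subinterval of $(s_i,0]$ of length $o(1)$. By Claim 1 and the distortion estimate, their distances decrease by $o(1)$. Since $\Ric\ge-o(1)$, the length of a curve that avoids the caps grows by a factor at most $1+o(1)$.

A minimizing geodesic between two pentagon points is too short to reach a set $\{|z|\le H\}$. Therefore, if $s_i\to0$, the pentagon distances change by $o(1)$, and some pentagon point must lie in a cap at time $s_i$.

\smallskip
\textbf{Claim 2.} \emph{For every $R\geq10$ there is $c>0$ such that, for large $i$, we have $s_i<-c$ and no cap meets $B_t(p,R)$ for $t\in[-c,0]$.}

Suppose not. By the last remark, there is a last time $t_i\in[s_i,0)$ at which a cap meets $B_t(p,R)$, and $t_i\to0$. Let $r_i$ be the radius of this cap.

\emph{Case 1: $r_i\to\infty$.} Then $|\Rm|=o(1)$ on $B_{t_i}(p,R)$, and afterward $|\Rm|\leq C/(t-t_i)$. By B.-L. Chen's local estimate \cite[Theorem 3.1]{BLChen}, these two facts bound $|\Rm|$ on $B_t(p,R/4)$ for $t\in[t_i,0]$. Lemma \ref{step} with $K=1/|t_i|$ gives $|\Rm|(p,0)\to0$. But $p$ lies on a neck of radius $1$.

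\emph{Case 2: $r_i$ is bounded.} Let $o$ be the tip, and let $W=\{o\}\cup\{0<z\le H+40\}$. Let $\gamma$ be a shortest path from $p$ to $W$; its length is at most $R-1$. Let $t_i'$ be the first later time at which the part $\{|z|\le H+10\}$ of a surgery neck meets $W\cup\gamma$, and put $t_i'=0$ if there is no such time. Until then $W\cup\gamma$ survives.

Just before any surgery at time $t_i'$, we have $d(o,\partial W)\ge35r_i$, $\mathrm{diam}\,\partial W\le5r_i$ and $W\subset B(o,Cr_i)$, where $C=C(n)$. Hence
\begin{equation}\label{bigexcess}
e(o;q,q')\ge65r_i\qquad\text{for all }q,q'\notin W.
\end{equation}
If $t'_i=0$, this contradicts \eqref{excess}. Suppose that $t_i'<0$. Then a new cap in the component of $p$ meets $W\cup\gamma$. It misses $\gamma$ by the choice of $t_i$, so it meets $W$. Its radius lies in $[r_i/4,4r_i]$. Thus $W$ lies near the middle of its $\delta$-neck. Two points outside $W$ on the axis through $o$, on opposite sides, violate \eqref{bigexcess}, since $\delta$ is small. This proves Claim 2.

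\smallskip
By the two claims, each ball of fixed radius about $y_i$ can be traced backward for a definite time, with no surgery and with bounded curvature. Shi's estimates give regularity.
\end{proof}

\begin{proposition}\label{continue}
There is $\delta_*\in(0,\delta^2]$ such that the following holds in the final slice of every $\rho$-flow with $\rho$ large. Let $x$ be the center of a $\delta_*$-neck, with depth at least $\rho^{10}$. Let $\gamma$ be a unit speed minimizing geodesic from $x$ of length at least $\rho^2$. Suppose that $s\le\rho^2/2$ and $r\le\rho$ on $\gamma([0,s])$. Then $\gamma(s)$ is the center of a $\delta^2$-neck. If $s=\rho^2/2$, it is the center of a $\delta_*$-neck.
\end{proposition}

\begin{proof}
Suppose that the first statement fails along a sequence with $\delta_*\to0$ and $\rho\to\infty$. Let $y_i=\gamma_i(s_i)$ be the first point that is not the center of a $\delta^2$-neck. By continuity it is the center of a $\delta$-neck. Rescale so that $r(y_i)=1$.

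If $s_i\to\infty$, Proposition \ref{improve} gives a contradiction. So $s_i$ is bounded. If $r(x_i)\to0$, the pentagon near $y_i$ contradicts Lemma \ref{thin}. Otherwise $y_i$ lies near the middle of the arbitrarily fine neck about $x_i$, again a contradiction.

Now fix $\delta_*$. The second statement follows from Proposition \ref{improve} for large $\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{cutting}}

Call a point of depth at least $\rho^{10}$ a \emph{candidate} if it is the center of a $\delta_*$-neck with $r\le\rho$, or of a $\delta^2$-neck with $r=\rho$. To each candidate attach the part $\{|z|\le2/\delta\}$ of its neck. Choose a maximal disjoint family of these parts, and perform surgery.

\emph{Proof of 1.} Suppose first that $Z$ contains the tip $o$ of a cap of radius less than $\rho/2$, coming from a candidate $y$ of depth at least $\frac32\rho^{10}$. Then $y$ is the center of a $\delta_*$-neck. There are two cases.

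\emph{Case 1: there is another tip $o'$ within distance $10\rho^2$ of $o$.} Suppose that some $q\in Z$ has $d(o,q)=50\rho^2$. Minimizing geodesics from $o$ to $o'$ and to $q$ both traverse the half neck of $o$. So the comparison angle at $o$ is small. The same holds at $o'$. The comparison angle at $q$ is then obtuse, and $d(o,q)\le d(o,o')$, a contradiction.

\emph{Case 2: there is no such tip.} Suppose that some $q\in Z$ has $d(o,q)=2\rho^2$. Let $\gamma$ be a minimizing geodesic in $V$ from $y$ to $q$. Followed from $q$, it stays in $Z$ and meets no cap until it reaches the cap of $o$. In particular its length exceeds $\rho^2$.

Let $s$ be the first parameter in $[0,\rho^2/2]$ with $r(\gamma(s))=\rho$, and put $s=\rho^2/2$ if there is none. By Proposition \ref{continue}, $\gamma(s)$ is a candidate. Since $r(y)<\rho/2$, we have $s\ge\rho/(2\delta^2)$. By maximality there is a cut within distance $10\rho/\delta$ of $\gamma(s)$. The nearest such cut gives $Z$ a second tip within distance $10\rho^2$ of $o$, a contradiction.

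In both cases $Z\subset B(o,50\rho^2)$, so $Z$ is compact.

It remains to consider a point $x$ with $|\Rm|(x)>1$. If $x$ lies in a cap, the radius of the cap is bounded by a constant, and we are done. Otherwise apply Lemma \ref{blowup}. There is $D$, independent of the large number $\rho$, such that either the component of $x$ in $V$ is compact with diameter at most $D$, or there is a candidate of radius at most $D$ within distance $D$.

Hence either $Z$ is an uncut component of diameter at most $D$, or some cut lies within distance $10D/\delta$ of $x$. The nearest cut has radius less than $\rho/2$, since otherwise $x$ would lie on its neck and have small curvature. So the preceding argument applies to $Z$.

\emph{Proof of 2.} The curvature of $Z$ is bounded by a constant. Moreover, $Z$ contains a ball of radius $c$ on which $\scal\ge c\rho^{-2}$. This is clear if $Z$ has a cap, and otherwise it follows from Shi's estimates at $x$. By Lemma \ref{step}, half of this lower bound persists at the center for a time $\tau_0=\tau_0(\rho)$.

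Take a sequence of such components with $\mu_0\to0$, and apply Lemma \ref{dich} at time $\tau_0$. In the first case $Z_i$ is strictly PIC2 for large $i$. It is then a spherical orbifold by \cite{BS}; see \cite[Section 5]{BW} for orbifolds.

In the second case, the lowest eigenspace of $\Ric$ is an almost parallel line field. On a cover of degree at most two it is dual to a unit one-form $\alpha$, and this cover is a manifold. The Weitzenb\"ock term on two-forms is positive on the cylinder. So the equation $\Delta_H\zeta=d\alpha$ has a unique solution. By the maximum principle and elliptic estimates, $\zeta\to0$ with all derivatives.

The form $\alpha-d^*\zeta$ is closed and almost parallel, and the deck transformation changes its sign. Its leaves have almost constant positive curvature. They are therefore compact, and are the fibers of a fibration over a circle. Give them the canonical round metrics from the proof of Lemma \ref{line}, which vary smoothly. This reduces the structure group to the isometry group of $S^{n-1}/\Gamma$. A connection and a metric on the circle, both invariant under the deck transformation, now give a metric on $Z_i$ that is locally isometric to $S^{n-1}\times\R$.\hfill$\square$

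\section{Proof of Theorem \ref{local}}

\subsection{Choice of constants}

Scale so that $\sigma=1$. Fix $\rho,\mu_0,\tau_0$ as in Theorem \ref{cutting}, with $\mu_0\le\rho^{-10}$ and $\tau_0$ small. Let $C_1\ge4C_0$ bound the curvature along the flows in part 2 of that theorem. By \eqref{dist}, we can choose $F$ and then a large $A\ge2\rho^{10}$ so that, for every $t>0$,
\begin{equation}\label{choiceA}
|R|\le C_1A/t\quad\text{and}\quad F(R)\le4/t\qquad\Longrightarrow\qquad\dist(R,X)\le\mu_0A/t.
\end{equation}
Next choose $\eps$ small, $E$ large and $D$ larger still, all depending only on $n$ and $\theta$. For a small $t_0>0$ put
\[
K_k=A/t_k,\qquad t_{k+1}=t_k+\eta/K_k,\qquad d_k=Dt_k^{1/4},\qquad L_k=5\sum_{i<k}d_i.
\]
The times $t_k$ form a geometric sequence with ratio $1+\eta/A$. So $L_k\le L(n,\theta)$ as long as $t_k\le2n$, whatever the value of $t_0$.

\subsection{The induction}

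Let $u=d_g(\cdot,M\setminus\Omega)$. At stage $k$ we have finitely many disjoint cuts in $\Omega$. Let $M_k$ be obtained by splitting $M$ along them, coning off, and removing certain compact components, which we call \emph{discarded}. We regard $M_k$ minus its tips as a subset of $M$. At a tip, define $u$ as the minimum of $u$ over the corresponding cut.

We construct a metric $g_k$ on the open set $N_k=\{u>L_k\}\subset M_k$ such that
\begin{gather}
|\Rm|\le K_k,\qquad f\le\eps(1+t_k),\qquad F\le1/t_k,\qquad\scal\ge(2-t_k/n)^{-1},\label{ind1}\\
d_g(x,y)\le d_{g_k}(x,y)+E\sqrt{t_k}\qquad\text{for }x,y\in N_k\text{ other than tips}.\label{ind2}
\end{gather}
All cuts will have $g$-diameter at most $E\sqrt{t_k}$. Thus the closure of $\{u\ge L_k+2E\sqrt{t_k}\}$ is compact in $N_k$, and \eqref{ind2} implies
\begin{equation}\label{depth}
u(x)>L_k+d+3E\sqrt{t_k}\qquad\Longrightarrow\qquad x\text{ has depth at least }d\text{ in }N_k.
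\end{equation}

\emph{The start.} Embed a neighborhood of $\overline\Omega$ isometrically in a closed manifold, and run the Ricci flow for time $t_0$. For small $t_0$, \eqref{ind1} and \eqref{ind2} hold on $N_0=\Omega$ by continuity. This is the only place where the size of the curvature of $g$ enters.

\emph{The flow.} Suppose that $N_k\neq\emptyset$ and $t_k<2n$. By \eqref{ind1} we have $2n-t_k\ge c(n)/K_k$. Since $\eta$ is small, $t_{k+1}<2n$. Apply Lemma \ref{extend} on $[t_k,t_{k+1}]$, and restrict the flow to $V_k=\{u>L_k+3d_k\}$.

We compare $f$, $F$ and $\scal$ with
\[
y_1=\eps\Big(1+\frac{t_k+t}2\Big),\qquad y_2=\frac1{2t-t_k},\qquad y_3=\Big(2-\frac{2t-t_k}{n}\Big)^{-1}.
\]
These functions satisfy $y_1'\ge Cy_1^2$, $y_2'=-2y_2^2$, $y_3'=\frac2ny_3^2$ and $2y_1<y_2$. Use \eqref{evol}, \eqref{depth} and $(\partial_t-\Delta)\scal\geq\frac2n\scal^2$. We apply Lemma \ref{step} first to $f-y_1$ on a neighborhood of $V_k$, and then to $F-y_2$ and $y_3-\scal$, each time on balls of radius $d_k/2$. The errors are at most
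\[
CK_ke^{-cd_k\sqrt{K_k}}=CAt_k^{-1}\exp\big(-cD\sqrt A\,t_k^{-1/4}\big).
\]
For large $D$ this is smaller than any prescribed multiple of $t_{k+1}-t_k$, for all $t_k\le2n$. At $t_{k+1}$, each $y_i$ improves on the bound required in \eqref{ind1} by a definite multiple of $t_{k+1}-t_k$. So the last three bounds in \eqref{ind1} hold on $V_k$ at time $t_{k+1}$. Also $F\le2/t$ throughout.

\emph{The surgery.} Rescale so that $K_{k+1}=1$. By \eqref{choiceA}, the last $\rho^{10}$ units of time form a $\rho$-flow. If this interval reaches back before $t_0$, we use the closed manifold there, whose rescaled curvature is negligible.

Apply Theorem \ref{cutting}. On each neck, choose the level $z_0\in[0,1]$ as far as possible from the levels of the earlier tips on it. The new cuts then lie in $M$ and are disjoint from the old ones. They are finite in number by compactness. Discard all the components $Z$ described in the theorem.

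Since $\hat g\ge g_k$, the distortion estimate for the complete flow shows that the error in \eqref{ind2} grows by at most $CK_k^{-1/2}$ during the flow. Surgery adds at most $C\rho K_k^{-1/2}$. So for large $E$, both \eqref{ind2} and the bound on the cuts hold at stage $k+1$.

As in \eqref{depth}, the points of $N_{k+1}$ have depth at least $2\rho^{10}K_{k+1}^{-1/2}$ in the final slice of $V_k$, if $D$ is large. Hence $|\Rm|\le K_{k+1}$ on $N_{k+1}$, and its new caps have radius between $\frac12\rho K_{k+1}^{-1/2}$ and $\rho K_{k+1}^{-1/2}$. The other bounds in \eqref{ind1} survive by Lemma \ref{surgery}. This completes the induction.

\subsection{The discarded components}

The times $t_k$ grow geometrically, so $N_k=\emptyset$ for some $k$ with $t_k<2n$. Thus every point with $u>L$ lies in a discarded piece. By Theorem \ref{cutting}(1) and the distance comparison above, a piece discarded at time $t$ has $g$-diameter at most $C\sqrt t$. After enlarging $L$, this is at most $L$.

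Run the Ricci flow on a discarded component for the time $\tau_0/K_{k+1}$. By \eqref{evol} we have $(\partial_t-\Delta)F\le CF^2$, so $F\le2/t_{k+1}$ persists. By \eqref{choiceA} and Theorem \ref{cutting}(2), the component is a quotient of $S^n$ or a compact quotient of $S^{n-1}\times\R$.

In the second case, make one more cut, along a two-sided cross-section that avoids the tips. Each resulting piece is a finite quotient of $S^{n-1}\times[-1,1]$, so it is spherical. This proves Theorem \ref{local}.\hfill$\square$

\section{Proof of Theorem \ref{main}}

\subsection{Passing to the whole manifold}

\begin{proposition}\label{global}
Under condition 2 of Theorem \ref{main}, with $\Lambda=16L^2$, a locally finite family of cuts splits $M$ into spherical pieces.
\end{proposition}

\begin{proof}
If $M$ is compact, take $\Omega=M$. Otherwise let $\sigma_j$ be the infimum of $\scal$ on $B(o,j)$, so that $L\sigma_j^{-1/2}\le j/4$ for large $j$. Carry out the induction of Section 5 with $\Omega=B(o,j)$, postponing the extra cuts of Section 5.3. Choose $t_0\to0$ so fast that the relative change of the curvature up to time $t_0$ tends to $0$. The constants $A,\rho,E$ are scale invariant, so they do not depend on $j$.

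Fix a large $R$. The following bounds are uniform for large $j$.

\emph{An upper bound for the time.} Repeat the induction for $\scal$ inside the $j$-th construction, using $\sigma_R$ and the distance to $M\setminus B(o,R)$. It shows that $B(o,R/2)$ is discarded by time $2n/\sigma_R$, in pieces of diameter at most $R/4$.

\emph{A lower bound for the time.} On any fixed ball, the same induction applies to $|\Rm|$, compared with a solution of $y'=Cy^2$. It bounds $|\Rm|$ on a slightly smaller ball for a definite time. Indeed, no surgery can interfere while this bound holds and $t$ is small, because surgery necks have $|\Rm|\ge c\rho^{-2}A/t$. So only boundedly many steps with surgery matter.

\emph{Bounds for the collars.} We prove the following by induction over these steps, on a large ball that shrinks by a bounded amount at each step.
\begin{enumerate}
\item[(a)] The cuts are bounded in number. They have disjoint collars of definite width, whose parametrizations are bounded in $C^2$ and have differentials with bounded inverses.
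\item[(b)] $g_k\le Cg$. For each $c>0$, the metric $g_k$ and its inverse are bounded in $C^1$ at $g$-distance at least $c$ from the cuts.
\end{enumerate}
The flow preserves (b), since $\int|\nabla\Ric|\,dt$ is bounded by Shi's estimates. A new neck contains boundedly many old tips. By the choice of $z_0$, a definite collar of the new cut stays at a definite distance from them. Since $g_k\leq Cg$, it stays at a definite $g$-distance from the old cuts.

The parametrization of this collar is then an isometry between two $C^1$-bounded metrics, so it is bounded in $C^2$. Each collar contains a $g$-ball of definite radius. This bounds the number of cuts, and also the orders of the groups $\Gamma$. So (a) holds, and Lemma \ref{surgery} gives (b).

A diagonal subsequence of the collars now converges in $C^1$ to a locally finite family of disjoint embedded collars. Approximate these by smooth ones. By isotopy extension, each resulting piece is carried to a piece of the $j$-th construction, for large $j$, by a diffeomorphism that is close to the identity and matches the collars. Finally make the postponed cuts.
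\end{proof}

\begin{proof}[Proof of Corollary \ref{width}]
Use $\sigma$ in place of $\sigma_j$. The limiting pieces have diameter at most $2L\sigma^{-1/2}$. Map thin collars of the cuts to the edges of the dual graph, and the rest of each piece to a vertex.
\end{proof}

\subsection{The equivalence of the three conditions}

Clearly 1 implies 2.

\emph{2 implies 3.} We assemble the spherical pieces as in \cite{CTZ,Hu1}. First we recall why, if $S^n/G$ has isolated singularities, the points with nontrivial isotropy form at most one antipodal pair.

Suppose that some isotropy group has order two. It is generated by the reflection in a point $p$. The product of the reflections in two distinct, nonantipodal points fixes a subspace of codimension two. So $G$ contains only one point reflection, and it preserves $\{\pm p\}$. A nontrivial element fixing another point would have trivial square, and would be a second point reflection.

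Suppose instead that all nontrivial isotropy groups $\Gamma$ have order at least three. Then $n$ is even. The nontrivial elements with fixed points are those of $G^+=G\cap SO(n+1)$, and each has exactly two. Counting gives $\sum(1-1/|\Gamma|)=2-2/|G^+|$, summed over the singular orbits of $G^+$. This forces two orbits, each consisting of one point.

So the regular part of a singular summand is a quotient of $S^{n-1}\times\R$. By rescaling and polar decomposition, the chart at each tip is isotopic to a linear isometric chart in normal coordinates. Hence all gluing maps may be taken to be isometries of the cross-sections.

Perform first the gluings with $\Gamma\ne1$. They produce manifolds with complete, locally cylindrical metrics, that is, quotients of $S^{n-1}\times\R$. The remaining gluings are ordinary connected sums.

\emph{3 implies 1.} We use a version of the construction of Micallef and Wang \cite{MW}. The curvature of $e^{2v}g$ is $e^{-2v}(\Rm+B\wedge g)$, where
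\begin{equation}\label{conf}
B=-\nabla^2v+dv\otimes dv-\tfrac12|dv|^2g.
\end{equation}
Moreover, $\iso(B\wedge g)$ is twice the sum of the four smallest eigenvalues of $B$.

Give the summands their standard metrics. Let $r$ be the distance to a gluing point, and put $v=\log(1+\eps/r)$ and $q=\eps/(r+\eps)$. Up to $O(q)$, the eigenvalues of $B$ are $(-2q+\frac32q^2)/r^2$, once, and $(q-\frac12q^2)/r^2$. The four smallest have sum $q/r^2$. So on a small punctured ball the new metric is $\theta(n)$-pinched, with $\scal\geq c(n)$.

For small $\eps$ we can cut off $v$ near the boundary of this ball. The new end is asymptotic to a cylinder of radius $\eps$. Use the same $\eps$ at paired points, and join the two ends by a neck of length at least $1$. The result is complete, and a rescaling gives $\scal\geq1$.\hfill$\square$

\subsection{Sharpness of the hypotheses}\label{examples}

A manifold as in condition 3 is exhausted by compact domains bounded by space forms. This is impossible if it has an end $S^1\times S^{n-2}\times[0,\infty)$, since a space form has no map of nonzero degree to $S^1\times S^{n-2}$. So condition 3 fails for $S^1\times\R^{n-1}$ and for $\R^2\times S^{n-2}$.

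\emph{The decay rate} (cf.\ \cite{BGS}). On $S^1\times\R^{n-1}$, multiply the flat metric by $(1+|x|^2)^{-a}$, where $0<a<1$. Put $q=|x|^2/(1+|x|^2)$. By \eqref{conf}, the eigenvalues of $(1+|x|^2)B$ are
\[
a(1-2q)+\tfrac12a^2q,\qquad-\tfrac12a^2q,\qquad a-\tfrac12a^2q\quad(n-2\text{ times}).
\]
All are at most $a$, and the four smallest have sum at least $a(1-a)$. So this complete metric is $\theta$-pinched with $\theta=\frac{1-a}{n(n-1)}$. Also
\[
\lim_{|x|\to\infty} d(o,\cdot)^2\,\scal\ge\frac{(n-1)a}{(1-a)^2}.
\]
Thus no faster decay rate is admissible in Theorem \ref{main}, and $\Lambda(n,\theta)\ge c(n)\theta^{-2}$ for small $\theta$.

\emph{The pinching} (cf.\ \cite{CW}). On $\mathbb H^2\times S^{n-2}$ take the complete metric $g_{\mathbb H^2}+h^2g_{S^{n-2}}$, where $h=\eps(\cosh r)^{-1/2}$. Then $\Delta h/h\le-\frac14$, and $\nabla^2h/h$ is bounded. The curvature tangent to the sphere tends uniformly to $+\infty$ as $\eps\to0$, while the other components do not depend on $\eps$.

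A unit isotropic form with no component in $\Lambda^2TS^{n-2}$ is $(e_1\pm ie_2)\wedge w$, with $e_1,e_2$ tangent to $\mathbb H^2$ and $w$ tangent to the sphere. Its curvature is $-\Delta h/(2h)\ge\frac18$. By compactness, $\iso\ge\frac14$ for small $\eps$. So pinching cannot be replaced in Theorem \ref{main} by a positive lower bound for the isotropic curvature.

\end{document}
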